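\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\KK}{\mathcal K}
\DeclareMathOperator{\sgn}{sgn}

\title[Irregular $D(n)$-quadruples]{There Are Only Finitely Many Irregular $D(n)$-Quadruples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n$ be a nonzero integer. A $D(n)$-quadruple consists of positive
integers $a<b<c<d$ whose six pairwise products become squares when $n$ is
added. It is regular if
$$n(a+b-c-d)^2=4(ab+n)(cd+n).$$
We prove that every irregular $D(n)$-quadruple satisfies $c<(2|n|)^K$ and
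$d<\exp((2|n|)^K)$, where $K$ is an absolute constant. This proves
Dujella's conjecture that there are only finitely many $D(n)$-quadruples
when $n$ is not a square. It also shows that there are only finitely many
$D(n)$-quintuples for every $n$.
\end{abstract}

\maketitle

\section{Introduction}

Let $n$ be a nonzero integer. A \emph{$D(n)$-$m$-tuple} is a set of $m$
positive integers such that $pq+n$ is a square whenever $p$ and $q$ are
distinct elements. The oldest integral examples are the $D(256)$-quadruple
$\{1,33,68,105\}$ of Diophantus and the $D(1)$-quadruple $\{1,3,8,120\}$ of
Fermat. A $D(n)$-quadruple $\{a,b,c,d\}$ is \emph{regular} if
\begin{equation}\label{eq:regular}
 n(a+b-c-d)^2=4(ab+n)(cd+n).
\end{equation}
This condition is symmetric in the four elements. Taking $a<b<c<d$, we see
that it forces $n$ to be a square. Conversely, when $n$ is a square, the
multiples by $\sqrt n$ of Euler's $D(1)$-quadruples give infinitely many
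regular $D(n)$-quadruples.

No $D(n)$-quadruple exists when $n\equiv2\pmod4$ \cite{Brown}. Dujella
\cite{DujellaExistence} constructed one for every other $n$ outside the set
$\{-4,-3,-1,3,5,8,12,20\}$. He later proposed the following; see
\cite{DujellaNumber,DujellaPetricevic}.

\begin{conjecture}[Dujella]\label{conj}
If $n$ is not a square, then there are only finitely many $D(n)$-quadruples.
\end{conjecture}

Dujella, Filipin and Fuchs \cite{DFF} proved this for $n=-1$. Bonciocat,
Cipu and Mignotte \cite{BCM} then showed that there is no quadruple for
$n=-1$ or $n=-4$. As far as we know, the conjecture has remained open for
every nonsquare $n$ that admits a quadruple. Among the squares, quintuples
have been excluded for $n=1$ \cite{HTZ} and $n=4$ \cite{BTF}. Recently He
and Togb\'e \cite{HeTogbe} proved that there are only finitely many
irregular $D(1)$-quadruples, with the explicit bound $c<10^{338}$.

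We treat all $n$ at once.

\begin{theorem}\label{thm:main}
There is an absolute constant $K$ such that, for every nonzero integer $n$,
every irregular $D(n)$-quadruple $\{a,b,c,d\}$ with $a<b<c<d$ satisfies
\[
 c<(2|n|)^K,\qquad d<\exp\bigl((2|n|)^K\bigr).
\]
\end{theorem}

\begin{corollary}\label{cor:main}
Conjecture~\ref{conj} is true. Moreover, for every nonzero integer $n$ there
are only finitely many $D(n)$-quintuples.
\end{corollary}

The multiples of the irregular quadruple $\{1,33,68,105\}$ show that a power
of $|n|$ is needed in the bound for $c$. The corollary remains true if
negative elements are allowed, because a tuple containing both signs lies in
$[-|n|,|n|]$. Our proof is a limiting argument, and we have not computed $K$.
In particular, it does not decide whether an irregular $D(1)$-quadruple exists.

For $n=1$, the Pell equations attached to a triple $\{a,b,c\}$ come with the
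small units $\sqrt{ac+1}+\sqrt{ac}$ and $\sqrt{bc+1}+\sqrt{bc}$. Linear forms
in logarithms then bound $\log d$ by a power of $\log c$, and the argument of
\cite{HeTogbe} depends on this. For general $n$, the corresponding numbers
are not units, and Baker's method bounds $\log d$ only by a power of $c$. The
following theorem replaces that step.

\begin{theorem}\label{thm:poly}
There is an absolute constant $K_0$ such that every $D(n)$-quadruple with
$a<b<c<d$ and $c\geq(2|n|)^{K_0}$ satisfies $d\leq c^{K_0}$.
\end{theorem}

Dujella \cite{DujellaSize} obtained a bound of this shape by the
hypergeometric method, under the additional assumption that $c$ exceeds a
fixed power of $b$. We use instead that the two numbers
\[
 \bigl(\sqrt{ac+n}+\sqrt{ac}\bigr)^2/n,\qquad
 \bigl(\sqrt{bc+n}+\sqrt{bc}\bigr)^2/n
\]
are both close to $1$ at the primes dividing $c$. Theorem~\ref{thm:height}
shows that high powers of two such numbers satisfy no polynomial relation of
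bounded degree and small height. The closest earlier results are those of
Beukers \cite{Beukers} and of Amoroso, Masser and Zannier \cite{AMZ}, where
the bases move on a fixed curve. Here they move in the plane. As in
\cite{AMZ}, we use Siegel's lemma and Wronskians. The use of closeness to $1$
comes from the theory of $G$-functions \cite{Bombieri}, and the passage from
the plane to a curve is modelled on the product theorem of Faltings
\cite{Faltings}.

By Theorem~\ref{thm:poly}, the Pell indices are bounded, so one can descend at
the cost of denominators bounded by a power of $2|n|$. We then apply the
congruence method of Dujella and Peth\H{o} \cite{DujellaPetho}, following its
development in \cite{DujellaFiniteness,HTZ,HeTogbe}. The denominators allow
initial terms that do not occur for $n=1$. Similar cases appear in the proof
by Filipin and Jurasi\'c \cite{FilipinJurasic} that nonconstant
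$D(1)$-quadruples in $\mathbf R[X]$ are regular. That statement fails in
$\mathbf C[X]$ \cite{DujellaJurasic}, and our argument also uses the ordering
of the real numbers.

Sections~\ref{sec:orders} and~\ref{sec:pell} set up the descent and the
congruences. Sections~\ref{sec:first}--\ref{sec:general} derive the bound for
$c$ from Theorem~\ref{thm:poly}. Section~\ref{sec:height}, which is
independent of them, contains the height estimate. The theorems are proved in
Section~\ref{sec:proofs}.

\section{Orders of magnitude}\label{sec:orders}

Fix a sequence $n=(n_i)$ of nonzero integers and a nonprincipal ultrafilter on
the index set. In Sections~\ref{sec:orders}--\ref{sec:general}, a
\emph{number} is a sequence of complex numbers. An equality or inequality is
said to hold if it holds on a set of the ultrafilter. The numbers then form an
algebraically closed field. This device only spares us repeated passages to
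subsequences. Exponents and indices of recurrences are ordinary integers,
independent of $i$.

Write $X\ll Y$ if $|X|\leq(2|n|)^j|Y|$ for some $j$, and $X\prec Y$ if
$Y\ll X$ fails. Write $X\asymp Y$ if $X\ll Y\ll X$, and $X\sim Y$ if
$X-Y\prec Y$. We call $X$ \emph{bounded} if $X\ll1$, and \emph{large}
otherwise. Maxima are taken with respect to absolute value.

Let $R$ be the ring of rational sequences with bounded denominator. Its
bounded elements form a field. Let $\KK$ be the algebraic closure of this
field, and call its elements \emph{constants}. Every nonzero constant is
$\asymp1$, so every large number is transcendental over $\KK$.

Put $\nu=\sqrt n$, with $\nu>0$ if $n>0$. The elements of $R$ have
\emph{class} $0$, those of $\nu R$ have \emph{class} $1$, and both kinds are
called \emph{pure}. If $n$ is a square, then $\nu R=R$. Otherwise
$R\cap\nu R=\{0\}$. Congruences are taken in the ring $R+\nu R$. We use the
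following facts throughout.
\begin{enumerate}[label=\textup{(P\arabic*)},leftmargin=3em]
\item A bounded pure number is a constant. If it is nonzero, it is a unit
of $R+\nu R$.
\item Let $q\neq0$ be pure, and suppose that $q$ divides a sum of pure
numbers. If each summand is $\ll q$, the quotient is a constant. If each
summand is $\prec q$, the sum is zero.
\item If $X$ and $Y$ are pure of the same class, $X$ is large and $X^2-Y^2$ is
bounded, then $X^2=Y^2$.
\end{enumerate}
For (P2), treat the two classes separately. For (P3), one of $X\pm Y$ is
large, so the other is $\prec1$.

Order the numbers of class $1$ by declaring $X$ positive if $\nu X>0$. A
\emph{tuple} is a set of positive numbers of class $1$ such that, for distinct
elements $p$ and $q$, the number $pq+1$ is the square of a number of class $1$.
The ratio of two elements is a positive real number. Dividing a sequence of
$D(n_i)$-quadruples by $\nu$ gives a quadruple in this sense, and
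\eqref{eq:regular} becomes
\[
 (a+b-c-d)^2=4(ab+1)(cd+1).
\]
A quadruple with $a<b<c<d$ is \emph{admissible} if $c$ is large. Our aim up to
Section~\ref{sec:general} is the following statement.

\begin{proposition}\label{prop:regular}
Every admissible quadruple is regular.
\end{proposition}

Multiplying an admissible quadruple by $\nu Q$, for a suitable bounded integer
$Q>0$, gives a sequence of integral $D(nQ^2)$-quadruples. Hence
Theorem~\ref{thm:poly} yields
\begin{equation}\label{eq:poly}
 d\ll c^{\,j}\quad\text{for some }j.
\end{equation}

For a triple $\{a,b,c\}$, write
\[
 ab+1=r^2,\qquad ac+1=s^2,\qquad bc+1=t^2,
\]
where $r,s,t\geq0$ have class $1$. The roots of the regularity equation in $d$
are $d_\pm=a+b+c+2abc\pm2rst$. Put
\[
 e=d_-(a,b,c),\qquad u=rs-at,\qquad v=rt-bs.
\]
Then $e$ has class $1$, while $u$ and $v$ have class $0$. Expansion gives
\begin{gather}
 ae+1=u^2,\qquad be+1=v^2,\qquad ce+1=(cr-st)^2,\label{eq:squares}\\
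 s=ru+av,\qquad t=rv+bu,\qquad ed_+=(c-a-b)^2-4r^2,\label{eq:inverse}\\
 2ut=b+c-a-e,\qquad r^2+s^2-2urs=a^2+1-u^2.\label{eq:conic}
\end{gather}

\begin{lemma}\label{lem:triple}
Let $a<b<c$ be a triple with $b$ large. If $b\prec c$, then $e\asymp c/(ab)$.
If $b\asymp c$, then $e$ and $u$ are constants, and $e=0$ when $a$ is large.
If $e=0$, then
\[
 c=a+b+2r,\qquad s=a+r,\qquad t=b+r.
\]
\end{lemma}

\begin{proof}
We have $d_+\sim4abc$. By \eqref{eq:inverse}, $e\ll c/(ab)$, and the two
sides have the same order if $b\prec c$. If $b\asymp c$, then $ae$ is bounded
and (P1) applies. If $e=0$, then $c=a+b\pm2r$. The minus sign would give
$2|r|<|a|$, contrary to $r^2\sim ab$.
\end{proof}

\begin{lemma}\label{lem:line}
Let $a\neq0$ and $W$ be constants, let $X$ be large, and suppose that
\[
 X^2+Y^2-2WXY=a^2+1-W^2,\qquad Y^2\in\KK+\KK X^2.
\]
Assume that $W\neq0$ or that $XY\in\KK+\KK X^2$. Then $Y=\mu X$ for a
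constant $\mu$, and
\[
 W^2=a^2+1,\qquad \{W+a,W-a\}=\{\mu,\mu^{-1}\}.
\]
\end{lemma}

\begin{proof}
In either case $XY=\mu X^2+\kappa$ with constants $\mu,\kappa$. Its square is
divisible by $X^2$ in $\KK[X^2]$, so $\kappa=0$. Substitution gives
$\mu^2-2W\mu+1=0$ and $W^2=a^2+1$.
\end{proof}

\section{Pell equations and congruences}\label{sec:pell}

Let $p,q$ be distinct elements of a tuple, with $p\ll q$ and $q$ large. Write
$pq+1=\sigma^2$ with $\sigma$ positive. Suppose that $f_0$ has class $1$ and
that
\[
 pf_0+1=X_0^2,\qquad qf_0+1=Z_0^2,
\]
where $X_0,Z_0$ are pure of the same class. Define, for $j\in\mathbf Z$,
\begin{gather*}
 X_{j\pm1}=\sigma X_j\pm pZ_j,\qquad Z_{j\pm1}=\sigma Z_j\pm qX_j,\\
 f_{j\pm1}=p+q+f_j+2pqf_j\pm2\sigma X_jZ_j.
\end{gather*}
Then $pf_j+1=X_j^2$ and $qf_j+1=Z_j^2$. Every $f_j$ has class $1$, and the
class of $X_j,Z_j$ alternates with $j$. Changing the signs of $X_0,Z_0$
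preserves or reverses $(f_j)$. We call this sequence the
\emph{$(p,q)$-chain} through $f_0$. For example, the neighbours of $b$ in its
$(a,c)$-chain are $d_\pm(a,b,c)$. We have
\begin{equation}\label{eq:sumprod}
\begin{aligned}
 f_{j+1}+f_{j-1}&=4pqf_j+2(p+q+f_j),\\
 f_{j+1}f_{j-1}&=(q-p-f_j)^2-4(pf_j+1).
\end{aligned}
\end{equation}
In terms of the Chebyshev polynomials,
\begin{equation}\label{eq:cheb}
 Z_{\pm j}=Z_0T_j(\sigma)\pm qX_0U_{j-1}(\sigma)\qquad(j\geq1).
\end{equation}
Modulo $q$ we have $Z_{j\pm1}\equiv\sigma Z_j$ and $\sigma^2\equiv1$, and the
second difference of $(f_j)$ is $2p$. Hence
\begin{equation}\label{eq:cong}
 f_j\equiv f_0+2j\sigma X_0Z_0+j^2p
 \equiv f_0+j(p+f_0-f_{-1})+j^2p\pmod q.
\end{equation}
The same holds with $p$ and $q$ interchanged. When $f_0=0$ we take
$X_0=Z_0=1$ unless another choice is specified, so that
$f_j\equiv j^2p+2j\sigma$. When $f_0=p$ is a constant, we take $Z_0=\sigma$,
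and $f_j$ is congruent to the constant $p+2jX_0+j^2p$.

If $pf_j$ is large, \eqref{eq:sumprod} shows that one neighbour of $f_j$ is
$\sim4pqf_j$ and that the other is $\ll\max(q,f_j)^2/(pqf_j)$. In particular,
\begin{equation}\label{eq:growth}
 f_j\sim(4pq)^{j-1}f_1\quad(j\geq1)
 \qquad\text{if $f_0\ll q$ and $pf_1$ is large.}
\end{equation}

\begin{lemma}\label{lem:size}
Suppose that $p,f_0\prec q$, and put $\omega=\max(1,|pf_0|)$. If $\omega$ is
large, orient the chain so that $|f_{-1}|\leq|f_1|$. Then
\[
 pf_j\asymp(pq)^{|j|}\omega^{\sgn j}\qquad(j\neq0).
\]
If $\omega$ is large, distinct nonzero indices of the same parity give
different orders of magnitude.
\end{lemma}

\begin{proof}
By \eqref{eq:sumprod}, $f_1f_{-1}\asymp q^2$ and $f_1+f_{-1}\ll q\omega$. The
sum is $\asymp q\omega$ if $\omega$ is large. Thus
$f_{\pm1}\asymp q\omega^{\pm1}$. Since $\omega\prec pq$, we may apply
\eqref{eq:growth} in both directions. The last assertion follows from
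$1\prec\omega\prec pq$.
\end{proof}

\begin{lemma}\label{lem:reduce}
Let $d$ be a term of a $(p,q)$-chain, with $q\prec d\ll q^j$ for some $j$.
Then the chain has a term $f$ of one of the following types.
\begin{enumerate}[leftmargin=3em]
\item[\textup{(E)}] $f\prec q$, and $f$ is at even distance from $d$.
\item[\textup{(O)}] $pf$ is bounded, and $f$ is at odd distance from $d$.
\end{enumerate}
In type \textup{O}, $f$ is a constant, and $f=0$ if $p$ is large.
\end{lemma}

\begin{proof}
A term $f_i\succ q$ has a neighbour $\ll f_i/(pq)$. After finitely many steps
we reach consecutive terms $f_1\succ q$ and $f_0\ll q$. Then
$f_{-1}\ll q^2/f_1\prec q$. One of $f_0,f_{-1}$ is of type E, unless
$f_0\asymp q$ and $f_0$ is at even distance from $d$. In that case
$f_{-1}\ll1/p$ is of type O.
\end{proof}

\begin{lemma}\label{lem:mixed}
Let $a\prec c$. Suppose that $Z^2=cf+1$ and $Z'^2=cg+1$, where $f,g,Z,Z'$ are
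pure, $af$ is bounded and $g\prec c$. If $sZ\equiv Z'\pmod c$, then
$\{f,g\}=\{0,a\}$.
\end{lemma}

\begin{proof}
If $f=0$, then $Z'=\pm s$ by (P2), so $g=a$. Otherwise $a,f$ are nonzero
constants, and $sZ=Z'+\kappa c$ with $\kappa\in\KK$. Squaring gives
\[
 Z'(2\kappa c+Z')=(af-\kappa^2)c^2+(a+f)c+1.
\]
Since $Z'\prec c$, we get $\kappa^2=af\neq0$. Hence $Z'$ is bounded, and so it
is a constant. Comparing coefficients gives $Z'^2=1$ and $2\kappa Z'=a+f$.
Thus $g=0$ and $f=a$.
\end{proof}

For an admissible quadruple, write
\[
 ad+1=x^2,\qquad bd+1=y^2,\qquad cd+1=z^2,
\]
with $x,y,z$ positive of class $1$. Suppose that $d\succ c$. We denote the
$(a,c)$-chain through $d$ by $(f_j)$ and the $(b,c)$-chain through $d$ by
$(g_j)$. However they are indexed, we write
\[
 d=f_M=g_N.
\]
By \eqref{eq:poly}, Lemma~\ref{lem:reduce} applies to both chains. Fix terms
$f$ and $g$ that it provides, and write $cf+1=z_f^2$ and $cg+1=z_g^2$. Then
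$z_f,z_g\prec c$. Modulo $c$, we have $z\equiv\pm z_f$ if $f$ is of type E, and
$z\equiv\pm sz_f$ if it is of type O. Likewise $z\equiv\pm z_g$ or
$z\equiv\pm tz_g$.

\begin{lemma}\label{lem:even}
If $f$ and $g$ are both of type \textup{E}, then $f=g$. Moreover, either
$f=0$, or $f$ is a constant in $\{a,b\}$, or $\{a,b,c,f\}$ is a quadruple.
\end{lemma}

\begin{proof}
By (P2), $z_f=\pm z_g$. The square roots of $af+1$, $bf+1$ and $cf+1$ have
class $1$, since the distances from $d$ are even. If $f\in\{a,b\}$, then $f$
is bounded by (P3). If $f\neq0$, then $f/c\sim(z_f/c)^2>0$, so $f$ is positive.
\end{proof}

\section{Close elements and bounded pairs}\label{sec:first}

\begin{proposition}\label{prop:close}
An admissible quadruple with $d\asymp c$ is regular.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:triple} to $\{a,c,d\}$ and $\{b,c,d\}$. Let $e_a,u_a$ and
$e_b,u_b$ be the resulting constants. If $b$ is bounded, \eqref{eq:conic} gives
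\[
 2(u_a-u_b)z=b+e_b-a-e_a\in\KK.
\]
As $z$ is large, $u_a=u_b$. Hence $a+e_a=b+e_b$ and $ae_a=be_b$. This gives
$b=e_a=d_-(a,c,d)$, so the quadruple is regular.

If $b$ is large, then $e_b=0$ and $b=c+d-2z$. A large $a$ would satisfy the
same equation, so $a$ is a constant. From $u_a=sx-az$ we obtain
\[
 r^2=a(c+d-2z)+1=(x-s)^2+2u_a-1.
\]
By (P3), $2u_a=1$. Now \eqref{eq:conic} shows that $s^2-sx+x^2$ is bounded.
This is impossible, since $s$ is large and $x/s$ is real.
\end{proof}

From here to the end of Section~\ref{sec:general}, $\{a,b,c,d\}$ is an
irregular admissible quadruple. Thus $d\succ c$. Also $d$ is not a neighbour of
$b$ in $(f_j)$, nor of $a$ in $(g_j)$.

\begin{lemma}\label{lem:common}
Suppose that $b\prec c$, that $f$ and $g$ are of type \textup{E}, and that $af$
is large. Then
\[
 c\ll bf\max(b,f),\qquad d\gg b^2c^2.
\]
If $a\asymp b$, then $c\ll abf$.
\end{lemma}

\begin{proof}
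Take $f_0=g_0=f$, with the orientations of Lemma~\ref{lem:size}. Then $M,N$
are even and nonzero, $f_{-1}\asymp c/(af)$ and $g_{-1}\asymp c/(bf)$. By
\eqref{eq:cong} and (P2),
\begin{equation}\label{eq:common}
 M(a+f-f_{-1})+M^2a=N(b+f-g_{-1})+N^2b.
\end{equation}
If $a\prec b$, then $g_{-1}\prec f_{-1}$, and \eqref{eq:common} gives
$f_{-1}\ll\max(b,f)$. If $a\asymp b$, Lemma~\ref{lem:size} gives $M=N$, so
$f_{-1}-g_{-1}=(M+1)(a-b)$. The sum formula in \eqref{eq:sumprod} then gives
$f_1-g_1=(4cf+1-M)(a-b)$. Subtract the two product formulas and divide by
$a-b$ to obtain
\[
 (M+1)f_1+(4cf+1-M)g_{-1}=a+b-2c-2f.
\]
Since $f_1\asymp acf$, it follows that $g_{-1}\ll a$. This proves both bounds
for $c$.

Suppose that $N=-2$. Then $d\asymp c^2/f$, and Lemma~\ref{lem:size} forces
$M=-2$. Equation \eqref{eq:common} becomes $a+f_{-1}=b+g_{-1}$. The sum
formulas for $d+f$ then give $af_{-1}=bg_{-1}$. Hence $f_{-1}=b$, contrary to
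irregularity. Thus $N\neq-2$, and Lemma~\ref{lem:size} gives $d\gg b^2c^2f$.
\end{proof}

\begin{proposition}\label{prop:bounded}
In an irregular admissible quadruple, $b$ is large.
\end{proposition}

\begin{proof}
Suppose that $a,b$ are constants, and take $f_0=f$ and $g_0=g$. By
Lemma~\ref{lem:size}, a term of type O makes $d$ comparable to an odd power of
$c$, and a term of type E prevents this. So $f$ and $g$ have the same type. In
type E, a large $f$ would give $c\ll f$ by Lemma~\ref{lem:common}. Hence $f,g$
are constants in both types, and $|M|=|N|\geq2$. Write $(X_j,Z_j)$ and
$(Y_j,Z'_j)$ for the coordinates of the two chains.

\smallskip
\noindent\emph{Type E.}
Here $f=g$. Choose the signs so that $M=N>0$ and $Z_0=Z'_0$. Multiplying
\eqref{eq:cong} by $Z_0$ and using (P2), we get
\[
 2X_0s-2Y_0t=M(b-a)Z_0.
\]
The square roots of $1+ac$, $1+bc$ and $1+fc$ are linearly independent over
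$\KK$ unless $f\in\{a,b\}$. The rest of this case does not use $a<b$, so let
$f=a$ and $Z_0=s$. Then $Y_0=0$ and $2X_0=M(b-a)$. The numbers $Z_M,Z'_M$ have
the same square and are both congruent to $s$ modulo $c$, so they are equal.
Their leading terms in \eqref{eq:cheb} give
\[
 (b/a)^{M/2}=1+X_0/a=1+\tfrac M2(b/a-1).
\]
Bernoulli's inequality forces $M=2$. Since $ab+1=Y_0^2=0$, we find
$(b-a)^2=X_0^2=a^2-ab$. This gives $a=b$, a contradiction.

\smallskip
\noindent\emph{Type O.}
Here $sz_f=\pm tz_g+\kappa c$ with $\kappa\in\KK$. If $\kappa=0$, then
$(1+ac)(1+fc)=(1+bc)(1+gc)$, so $f=b$ and $g=a$. With
$X_0=Y_0=r$, $Z_0=t$ and $Z'_0=s$, \eqref{eq:cong} gives
\[
 2(M-N)rst+(M^2-1)(a-b)\in\KK c.
\]
Since $st\notin\KK(c)$, the first term vanishes. Then $M^2=1$, a contradiction.

If $\kappa\neq0$, squaring shows that $sz_f$ and $tz_g$ lie in $\KK(c)$. Hence
$f=a$ and $g=b$. Now $z_f=\pm s$ has both classes, so $n$ is a square and
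$a,b$ are positive real numbers. Take $Z_0=s$, $Z'_0=t$ and $M=N=2m+1\geq3$.
By \eqref{eq:cheb}, $Z_M$ and $Z'_M$ are polynomials in $c$ with constant term
$1$, so they are equal. Their leading coefficients give
\[
 a^m\bigl(a\pm\sqrt{a^2+1}\bigr)=b^m\bigl(b\pm\sqrt{b^2+1}\bigr).
\]
The two signs must agree. For either sign, the absolute value of the left side
is strictly increasing in $a>0$. This contradicts $a<b$.
\end{proof}

\section{Balanced triples}\label{sec:balanced}

In this section $b\asymp c$, so $e$ and $u$ are constants. Let $(h_j)$ be the
$(a,b)$-chain through $d$, and write $d=h_L$.

\begin{lemma}\label{lem:through-e}
Both $(f_j)$ and $(h_j)$ contain $e$. If $e=0$, so does $(g_j)$.
\end{lemma}

\begin{proof}
Since $b\asymp c$, the results of Section~\ref{sec:pell} and the argument
below also apply with $b$ and $c$ interchanged. It therefore suffices to treat
$(f_j)$ and $(g_j)$. If $f,g$ are both of type E and $\{a,f,b,c\}$ is a
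quadruple, Proposition~\ref{prop:close} shows that it is regular, so $f=e$. By
Lemma~\ref{lem:even},
\begin{equation}\label{eq:EE}
 f=g\in\{0,a,e\}\qquad\text{if both terms are of type E,}
\end{equation}
and the value $a$ occurs only if $a$ is a constant.

Suppose first that $a$ is large, so that $e=0$. By \eqref{eq:EE} we may assume
that one of $f,g$ is of type O. That term is $0$. Lemma~\ref{lem:triple} gives
$t\equiv\pm s\pmod c$, so $z$ is congruent to both $s$ and $t$ up to sign. If
the other term is also of type O, we are done. Otherwise let $(p,\sigma)$ be
the corresponding pair $(a,s)$ or $(b,t)$, and call that term $\phi$. Then
$c\phi+1=(\sigma+\kappa c)^2$ for a constant $\kappa$ of class $0$, whence
\[
 \phi=p+2\kappa\sigma+\kappa^2c,\qquad
 p\phi+1=(p+\kappa\sigma)^2+1-\kappa^2.
\]
By (P3), either $p\phi$ is bounded or $\kappa^2=1$. So $\phi$ is $0$ or a
neighbour of $0$.

Now let $a$ be a constant. We claim that $(g_j)$ contains $0$ or $a$, and that
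$(f_j)$ contains $0$, $a$ or $e$. For two terms of type E, this follows from
\eqref{eq:EE}, since $e$ and $a$ are neighbours in a $(b,c)$-chain. If $f$ is
of type O and $g$ of type E, use Lemma~\ref{lem:mixed}. If $g$ is of type O,
then $g=0$ and $z\equiv\pm t\equiv\mp s(cr-st)\pmod c$. For $f$ of type O this
gives $z_f=\pm(cr-st)$, so $f=e$. For $f$ of type E, Lemma~\ref{lem:mixed} gives
$\{e,f\}=\{0,a\}$. This proves the claim.

The real constant $u$ satisfies $2u\sim(b+c)/t$, and $t^2\sim bc$. Hence
$u\geq1$, with equality only if $e=0$. If $(g_j)$ contains $a$, take $g_0=a$
and $g_{-1}=e$, and put $\xi=N(N+1)$. Otherwise $e\neq0$ and $u>1$. In that
case take $g_0=0$ and put $\xi=N(N+1/u)$. In both cases $\xi\neq0$. By
\eqref{eq:cong} and \eqref{eq:conic},
\begin{equation}\label{eq:xi}
 d\equiv\xi b+\text{constant}\pmod c.
\end{equation}

If $(f_j)$ contains $a$, then $d$ is congruent to a constant, and
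\eqref{eq:xi} gives $c\in\KK+\KK b$. Lemma~\ref{lem:line}, applied to
\eqref{eq:conic}, yields $u^2=a^2+1$. Thus $e=a$.

If $(f_j)$ contains $0$, then $d\equiv M^2a+2Ms$ with $M\neq0$, and
\eqref{eq:xi} gives $s\in\KK+\KK b+\KK c$. Suppose that $e\neq0$, and put
\begin{equation}\label{eq:lambda}
 \lambda=u+\sqrt{u^2-1}>1.
\end{equation}
By \eqref{eq:conic}, $(s-\lambda r)(s-\lambda^{-1}r)$ is bounded. So one factor
is $\ll1/r$, and $c-\lambda^{\pm2}b$ is bounded for one choice of sign. Every
element of $\KK+\KK b+\KK c$ is therefore bounded or $\asymp b$. This
contradicts $s^2\asymp b$, so $e=0$.
\end{proof}

\begin{proposition}\label{prop:balanced}
No irregular admissible quadruple has $b\asymp c$.
\end{proposition}

\begin{proof}
Suppose first that $e\neq0$. Then $a$ is a constant, and $c\sim\lambda^2b$
with $\lambda$ as in \eqref{eq:lambda}. Take $f_0=h_0=e$ and $M,L>0$. By
\eqref{eq:sumprod}, either $f_1=b$ or $f_1\sim c^2/b$, and either $h_1=c$ or
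$h_1\sim b^2/c$. By \eqref{eq:growth},
\[
 d\sim(4ac)^{M-1}f_1\sim(4ab)^{L-1}h_1.
\]
Hence $L=M\geq2$ and $\lambda^{2(M-1)}\sim h_1/f_1$. This requires $M=2$ and
$f_1=b$, contrary to irregularity.

Now let $e=0$, and take $f_0=g_0=h_0=0$. Then
\[
 f_{-1}=b,\quad f_1=4a+b+4r,\quad g_{-1}=a,\quad g_1=a+4b+4r,\quad
 h_{\pm1}=a+b\pm2r.
\]
We have $|L|,|M|,|N|\geq2$. It suffices to show that $M=-2$ or $N=-2$.

If $a\prec b$, compare $h_L$ and $g_N$ modulo $b$. By (P2),
\[
 L^2a+2Lr=N^2(a+2r)+2Nr.
\]
Since $r\succ a$, we get $L=N^2+N$ and $L^2=N^2$. Hence $N=-2$.

If $a\asymp b$, then $|M|=|N|$ by \eqref{eq:growth}. When $a\sim b$, we have
$f_1\sim g_1\sim9a$ and $f_{-1}\sim g_{-1}=a$, so $M=N$. Then \eqref{eq:cong}
gives $(M^2+2M)(b-a)\equiv0\pmod c$, and $M=-2$ by (P2). When $b-a\asymp b$,
we also have $h_{-1}=((b-a)^2-4)/c\asymp b$. Thus $|L|=|M|$ and
\[
 (c/b)^{|M|-1}\sim h_{\sgn L}/f_{\sgn M}.
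\]
The right side has absolute value at most $1$ if $M>0$, and at most $c/b$ if
$M<0$. Since $c/b-1$ is positive and $\asymp1$, it follows that $M=-2$.
\end{proof}

\section{Unbalanced triples}\label{sec:general}

We may now assume that $1\prec b\prec c$. Then $e\asymp c/(ab)$, and
$a,b,e,s,t$ are all $\prec c$.

\begin{lemma}\label{lem:cases}
One of the following holds.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=3em]
\item $g=0$, and either $f=0$ or $f=a$ is a constant.
\item For some labelling $\{p,p'\}=\{a,b\}$, the $(p,c)$-chain contains $0$ at
odd distance from $d$, and the $(p',c)$-chain contains $p$ at even distance
from $d$.
\item $f=g=a$ is a constant, and both terms are of type \textup{E}.
\item $f=g=e$ is positive, and both terms are of type \textup{E}.
\item $f=g$, both terms are of type \textup{E}, and $\{a,b,c,f\}$ is an
irregular quadruple.
\end{enumerate}
\end{lemma}

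\begin{proof}
If $g$ is of type O, then $g=0$ and $z\equiv\pm t\pmod c$. In this case
Lemma~\ref{lem:mixed} excludes type O for $f$, since $b\notin\{0,a\}$. Hence
$z_f=\pm t$ and $f=b$, which is (ii) with $p=b$. If $g$ is of type E and $f$
of type O, Lemma~\ref{lem:mixed} gives (i), or (ii) with $p=a$. If both terms
are of type E, use Lemma~\ref{lem:even} and $f\prec c\prec d_+$.
\end{proof}

\begin{lemma}\label{lem:case1}
Case \textup{(i)} is impossible.
\end{lemma}

\begin{proof}
Take $f_0=f$ and $g_0=0$. By \eqref{eq:cong} and (P2), $N^2b+2Nt$ is either a
constant or equal to $M^2a+2Ms$. Since $t\succ b$ and $s\succ a$, the second
alternative holds, and $Ms\sim Nt$. Thus $a\asymp b$. Lemma~\ref{lem:size}
gives $|M|=|N|$, so $M=N$. Using $t-s=(b-a)c/(s+t)$, we obtain
$M(s+t)+2c=0$. This contradicts $s,t\prec c$.
\end{proof}

In case (ii), put $\sigma^2=pc+1$. Index the $(p,c)$-chain from $0$, and index
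the $(p',c)$-chain so that $p$ and $e$ have indices $0$ and $-1$. In this case
let $M$ and $N$ denote the respective indices of $d$. Then $M$ is odd, $N$ is
even and nonzero, and \eqref{eq:cong} gives
\begin{equation}\label{eq:mixed}
 2M\sigma=N(N+1)p'-Ne+(N+1-M^2)p.
\end{equation}
Put $w=ru-av$ if $p=a$, and $w=rv-bu$ if $p=b$. Then $w$ has class $1$ and
$w^2\equiv1\pmod p$. By \eqref{eq:squares} and \eqref{eq:inverse}, every triple
satisfies
\begin{equation}\label{eq:w}
\begin{gathered}
 \sigma w=1+p(p'+e-p),\\
 (\sigma+w)^2=4(pp'+1)(pe+1),\qquad(\sigma-w)^2=4p^2(p'e+1).
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:case2}
Case \textup{(ii)} is impossible if $p$ is large.
\end{lemma}

\begin{proof}
Write $\{p',e\}=\{Q,q\}$ with $|q|\leq|Q|$, and write \eqref{eq:mixed} as
$\sigma=\lambda Q+\lambda'q+\kappa p$. The coefficients are rational and
$\lambda\neq0$. Since $\sigma\succ p$, we have $\sigma\ll Q$. Also
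$\sigma^2\asymp p^2Qq$. Hence $q\prec Q$ and $\sigma\asymp Q\asymp p^2q$. Put
\[
 A=1-\lambda'/\lambda,\qquad B=-1-\kappa/\lambda,\qquad
 \varepsilon=w-p/\lambda.
\]
The first identity in \eqref{eq:w} gives
\[
 \varepsilon\sigma=1+Aqp+Bp^2\ll\sigma.
\]
Thus $\varepsilon$ is a constant. As $\varepsilon^2\equiv1\pmod p$, we have
$\varepsilon=\pm1$. Comparison with $\sigma\asymp p^2q$ shows that $q$ is a
constant and that $B\neq0$.

Put $j=\varepsilon/\lambda$. Then $\varepsilon w=1+jp$, and $Q$ is a polynomial
in $p$ over $\KK$ with leading term $jBp^2$. The identities \eqref{eq:w} now
hold in $\KK[p]$. The leading terms of the last one give $B=4qj$. The middle
one shows that $\sigma+w$ vanishes at $p=-1/q$, so $A-2=B/q^2-j/q=3j/q$.
Therefore
\[
 (A-2)B=12/\lambda^2.
\]
If $Q=e$, the left side is $1-M^2\leq0$, a contradiction. If $Q=p'$, the
equation becomes
\[
 N^2(N+1)^2=M^2(N^2+48).
\]
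Since $N$ is even and $N^2+48$ is a square, $N=\pm4$. Then $|M|$ is $5/2$ or
$3/2$, again a contradiction.
\end{proof}

From now on $w=ru-av$. By \eqref{eq:inverse} and \eqref{eq:w},
\begin{equation}\label{eq:w-conic}
 s=2ru-w,\qquad sw=1+a(b+e-a),\qquad r^2+u^2-2wru=a^2+1-w^2.
\end{equation}

\begin{lemma}\label{lem:case3}
Cases \textup{(ii)} and \textup{(iii)} are impossible.
\end{lemma}

\begin{proof}
In case (ii), we may assume that $p=a$ is a constant. In case (iii), take
$f_0=g_0=a$ and $g_{-1}=e$. Then $M,N$ are even and nonzero, and
\begin{equation}\label{eq:aa}
 N(N+1)b-Ne+Na=2M\rho+M^2a,\qquad\rho^2=a^2+1.
\end{equation}
Since $s^2\asymp be$, either \eqref{eq:mixed} or \eqref{eq:aa} forces
$b\asymp e$. Hence $s\asymp b$ and $c\asymp b^2$, and $w$ is a constant.
Lemma~\ref{lem:size} gives
\begin{equation}\label{eq:MN}
 2|M|=3|N|+\sgn N-1.
\end{equation}

We check that Lemma~\ref{lem:line} applies to \eqref{eq:w-conic}. In case
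(iii), $e-(N+1)b$ is a constant, so it suffices to show that $w\neq0$. If
$w=0$, then $b+e=a-1/a$, whence $N=-2$ and $|M|=2$. Equation \eqref{eq:aa}
then becomes $(\rho\pm a)^2=0$, contrary to $\rho^2-a^2=1$. In case (ii),
multiplying \eqref{eq:mixed} by $w$ shows that
\[
 \bigl(2Ma-wN(N+1)\bigr)b+(2Ma+wN)e\in\KK.
\]
If both coefficients vanished, then $N=-2$, and \eqref{eq:MN} would make $M$
even. Hence $e\in\KK+\KK b$. By \eqref{eq:mixed}, the same holds for $s$, and
so for $ru$.

In both cases we obtain $u=\mu r$, $w^2=a^2+1$ and
$\{w+a,w-a\}=\{\mu,\mu^{-1}\}$. Put $\theta=\mu^2$, so that
\[
 4\theta w^2=(1+\theta)^2,\qquad 2a\mu=\pm(\theta-1)\neq0.
\]
The numbers $b$, $s=2\mu r^2-w$, $c=(s^2-1)/a$ and $t=(rs-u)/a$ are polynomials
in $r$ over $\KK$. By \eqref{eq:cheb}, so is $z$. At $r=0$ we have $s=-w$,
$c=a$ and $t=0$. As $N$ is even, the $(b,c)$-chain gives $z(0)^2=w^2$. In the
$(a,c)$-chain, the initial coordinates agree up to sign at $r=0$, so each step
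multiplies them by $s\pm a$. Consequently,
\[
 w^2=w^2\theta^{\pm M}\ \text{ in case (iii)},\qquad
 w^2=\theta^{\pm M}\ \text{ in case (ii)}.
\]

In case (iii), the coefficient of $r^2$ in \eqref{eq:aa} gives $\theta=N+1$.
Since $\theta^M=1$, we get $\theta=-1$. Then $w=0$, which was excluded.

In case (ii), the coefficient of $r^2$ in \eqref{eq:mixed} gives
\begin{equation}\label{eq:theta}
 (N+2M')\theta=N^2+N+2M',\qquad M'=\pm M.
\end{equation}
As $N\neq0$, this shows that $\theta$ is rational. One of the numbers
$\theta'=\theta^{\pm1}$ satisfies $2\theta'^j=\pm(1+\theta')$, where
$j=(|M|+1)/2$. By \eqref{eq:MN}, $j\geq2$. Since $\theta'\neq1$, the rational
root test leaves only $\theta'=-1/2$ and $j=2$. Then $|M|=3$ and $N=2$, so
\eqref{eq:theta} gives $\theta\in\{0,3/2\}$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:case4}
Case \textup{(iv)} is impossible.
\end{lemma}

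\begin{proof}
Here $z_f=\pm(cr-st)$ has both classes. So $n$ is a square, and $a,b,e$ are
positive real numbers. Take $f_0=b$, $g_0=a$ and $f_{-1}=g_{-1}=e$. Then $M,N$
are odd, and $|M|,|N|\geq3$. With $\Delta=M-N$, \eqref{eq:cong} gives
\[
 \Delta(a+b-e)+(M^2-1)a-(N^2-1)b=0.
\]
Thus $\Delta\neq0$, and Lemma~\ref{lem:size} forces $a\prec b$. Moreover,
\[
 e=\lambda a+\theta b,\qquad
 \lambda=1+\frac{M^2-1}{\Delta},\qquad\theta=1-\frac{N^2-1}{\Delta}.
\]
Suppose that $\theta=0$, so that $M=N^2+N-1$. Lemma~\ref{lem:size} gives
$d\succ c^M$. It also gives $d\ll c^{2N+1}$ if $N\geq3$, and
$d\ll c^{2|N|-2}$ if $N\leq-3$. These bounds are incompatible.

Hence $e\asymp b$. By (P3), $e\neq b$, so $\{a,b,e\}$ is a triple. If $a$ is
large, Lemma~\ref{lem:triple} gives $(\lambda-1)a+(\theta-1)b=\pm2r$, contrary
to $a\prec r\prec b$. If $a$ is a constant, then $s\asymp b\asymp sw$, so $w$
is a nonzero constant. Since $u^2=\theta r^2+\lambda a^2+1-\theta$,
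Lemma~\ref{lem:line} gives
\[
 \lambda a^2=\theta-1,\qquad4a^2\theta=(\theta-1)^2.
\]
Therefore $\theta>0$ and $(\lambda-1)(\theta-1)=3\theta+1>0$. But this product
equals $-(M^2-1)(N^2-1)/\Delta^2<0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:regular}]
We have shown that every irregular admissible quadruple has $1\prec b\prec c$
and belongs to case (v). The irregular quadruple $\{a,b,f,c\}$ is again
admissible. Its largest element is $c$, and its two middle elements are $b$ and
$\max(a,f)$. By Proposition~\ref{prop:bounded}, $\max(a,f)$ is large. Hence
Lemma~\ref{lem:common} gives
\[
 c\ll bf\max(b,f),\qquad d\gg b^2c^2.
\]
The second bound is thus valid for every irregular admissible quadruple.
Applied to $\{a,b,f,c\}$, it gives
\[
 c\gg b^2\max(a,f)^2\succ bf\max(b,f),
\]
which contradicts the first.
\end{proof}

\section{A height estimate for powers}\label{sec:height}

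We return to ordinary numbers and to the usual meaning of $O$ and $o$. The
absolute values of a number field $F$ are normalized so that the product
formula holds and $h(\alpha)=\sum_v\log\max(1,|\alpha|_v)$ is the absolute
logarithmic height. The height of a polynomial or linear form is the
projective height of its coefficients. For an integer polynomial $W$, let
$\|W\|$ be the sum of the absolute values of its coefficients.

For $\beta,\gamma\in F\setminus\{1\}$, put
$\delta_v=\max(|\beta-1|_v,|\gamma-1|_v)$. Let $S$ be the set of finite places
with $\delta_v<1$, and put
\[
 \ell(\beta,\gamma)=\sum_{v\in S}\log(1/\delta_v).
\]
This is the logarithmic greatest common divisor of $\beta-1$ and $\gamma-1$.

\begin{theorem}\label{thm:height}
For every integer $D\geq1$ and every $0<\kappa<1$, there is $\varepsilon>0$
with the following property. Let $[F:\mathbf Q]\leq D$, let
$\beta,\gamma\in F^\times$ be multiplicatively independent, and let $H,M$ be
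real numbers with
\[
 h(\beta),h(\gamma)\leq H,\qquad\ell(\beta,\gamma)\geq\kappa H,\qquad
 1/\varepsilon\leq M\leq\exp(DH).
\]
Let $m,l$ be integers in $[\kappa M,M]$. If a nonzero $P\in F[U,V]$ of degree
at most $D$ vanishes at $(\beta^m,\gamma^l)$, then $h(P)>\varepsilon MH$.
\end{theorem}

We use three standard results.
\begin{enumerate}[label=\textup{(T\arabic*)},leftmargin=3em]
\item \emph{Siegel's lemma} \cite[Section~2.9]{BombieriGubler}. Consider at
most $N/(2D)$ linear forms in $N$ variables over a number field of degree at
most $D$, each of height at most $h_0$. They have a common zero in
$\mathbf Z^N\setminus\{0\}$ with coordinates at most $N\exp(h_0)$ in absolute
value.
\item \emph{Gelfond's inequality} \cite[Section~1.6]{BombieriGubler}. If
$W=W_1\cdots W_j\neq0$ in $\mathbf Z[x,y]$, then
$\sum_i\log\|W_i\|\leq\log\|W\|+2\deg W$.
\item \emph{The Brownawell--Masser inequality} \cite{BrownawellMasser}. Let
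$u_1,\ldots,u_j$ be nonzero rational functions on a smooth projective curve of
genus $g$ over $\overline{\mathbf Q}$, with all zeros and poles in a finite set
$\Sigma$. If their sum vanishes and no proper nonempty subsum does, then
$\deg(u_1/u_2)\leq j^2(|\Sigma|+2g)$.
\end{enumerate}

\begin{lemma}\label{lem:resultant}
Let $W_1,W_2\in\mathbf Z[x,y]$ have no nonconstant common factor. If they meet
at $(\beta,\gamma)$ with intersection multiplicity $I\geq1$, then
\[
 I\,h(\beta)\leq\deg W_2\,\log\|W_1\|+\deg W_1\,\log\|W_2\|.
\]
\end{lemma}

\begin{proof}
Their resultant with respect to $y$ is a nonzero element of $\mathbf Z[x]$
that vanishes at $\beta$ to order at least $I$. Its logarithmic Mahler measure
is therefore at least $I\,h(\beta)$. Expansion of the Sylvester determinant
bounds its norm by $\|W_1\|^{\deg W_2}\|W_2\|^{\deg W_1}$.
\end{proof}

Suppose that Theorem~\ref{thm:height} fails for some $D$ and $\kappa$. We then
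have a sequence of counterexamples with
\[
 M\to\infty,\qquad H\to\infty,\qquad h(P)=o(MH).
\]
All statements in the rest of this section concern sufficiently late terms of
this sequence. Since $h(\beta-1)\geq\ell(\beta,\gamma)$,
\begin{equation}\label{eq:hbeta}
 h(\beta)\geq\kappa H-\log2.
\end{equation}

Put $\theta_x=x\,\partial/\partial x$ and $\theta_y=y\,\partial/\partial y$. We
construct an auxiliary function in two settings.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=3em]
\item Here $G=0$ and $E=1$. The operators are $\theta_x$ and $\theta_y$. The
module $\mathcal A_k$ consists of the polynomials in $\mathbf Z[x,y]$ of degree
less than $k$ in each variable.
\item Here $G\in\mathbf Z[x,y]$ is nonzero, its degree is at most a fixed
integer $E$, $\log\|G\|=o(H)$ and $G(\beta,\gamma)=0$. The only operator is
$\partial=(\theta_yG)\theta_x-(\theta_xG)\theta_y$. The module $\mathcal A_k$
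consists of the polynomials in $\mathbf Z[x]$ of degree less than $k$.
\end{enumerate}

\begin{lemma}\label{lem:auxiliary}
In either setting, there is an integer $C=C(D,\kappa,E)$ with the following
property. Fix $0<\eta<\kappa$ and put $k=\lfloor\eta M\rfloor$. Then there are
$A_{ij}\in\mathcal A_k$, for $i,j\geq0$ and $i+j<C$, not all zero and of norm
at most $\exp(o(MH))$, such that
\[
 \Phi=\sum_{i+j<C}\beta^{mi}\gamma^{lj}\varphi_{ij},\qquad
 \varphi_{ij}=A_{ij}\,x^{-mi}y^{-lj},
\]
satisfies $\mathcal D\Phi(\beta,\gamma)=0$ for every product $\mathcal D$ of at
most $k$ of the operators.
\end{lemma}

\begin{proof}
Choose an integer $\tau$ with $(\tau-1)\kappa\geq2E+D+3$, and put
\[
 C=4D^2E\tau^2,\qquad T=\tau k.
\]
Division by $P$, for a monomial order compatible with the degree, gives
\begin{equation}\label{eq:division}
 \beta^{mi}\gamma^{lj}=\sum_{q=1}^{DC}\lambda_{ijq}\omega_q\qquad(i+j<C),
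\end{equation}
with $\lambda_{ijq},\omega_q\in F$. Indeed, at most $DC$ monomials of degree
less than $C$ are not divisible by the leading monomial of $P$. The division
takes a bounded number of steps. Hence the vector formed by $1$ and all the
$\lambda_{ijq}$ has height $O(h(P)+1)=o(MH)$.

Put $X=x-1$ and $Y=y-1$, and regard Laurent polynomials in $x,y$ as power
series in $X,Y$. In $\mathbf Z[[X,Y]]$, let $\mathfrak m=(X,Y)$ and
$\mathfrak a=(G)+\mathfrak m^T$. We define an integer $\Delta\neq0$ and a
$\mathbf Z$-linear map $\rho$, vanishing on $\mathfrak m^T$, such that
\begin{equation}\label{eq:rho}
 \Delta\psi\equiv\rho(\psi)\pmod{\mathfrak a}
 \qquad(\psi\in\mathbf Z[[X,Y]]).
\end{equation}
In setting (a), let $\Delta=1$ and let $\rho$ be truncation to degree less than
$T$. Its image is spanned by at most $T^2$ monomials.

In setting (b), give $X^iY^j$ the weight $i+(E+1)j$. The terms of $G$ have
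distinct weights. Let $g_0Z$ be the term of least weight, where $Z$ is a
monomial. Start with the truncation of $\psi$. Multiply by $g_0$, and use $G$
to replace each multiple of $Z$ by terms of greater weight. After $(E+1)T$
such rounds, all remaining multiples of $Z$ lie in $\mathfrak m^T$. A final
truncation defines $\rho(\psi)$, with $\Delta=g_0^{(E+1)T}$. The image of $\rho$
lies in the span of the monomials of degree less than $T$ that are not
divisible by $Z$, and there are at most $ET$ of these. Both $\Delta$ and the
matrix entries of $\rho$ are at most $(2^E\|G\|)^{(E+1)T}=\exp(o(MH))$ in
absolute value.

We impose the linear conditions
\begin{equation}\label{eq:system}
 \sum_{i+j<C}\lambda_{ijq}\,\rho(\varphi_{ij})=0\qquad(1\leq q\leq DC)
\end{equation}
on the coefficients of the $A_{ij}$. In setting (a), there are at most $DCT^2$
equations and at least $C^2k^2/2$ unknowns. In setting (b), these numbers are
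$DCET$ and $C^2k/2$. For $|p|=O(M)$, the first $T$ coefficients of $(1+X)^p$
are at most $2^{|p|+T}=\exp(O(M))$ in absolute value. So every equation has
height $o(MH)$, and (T1) gives polynomials $A_{ij}$ of the required size.

Let $v\in S$. Then $\beta,\gamma$ are $v$-adic units. By
\eqref{eq:division}--\eqref{eq:system},
\[
 \Delta\Phi=\sum_{i+j<C}\beta^{mi}\gamma^{lj}
 \bigl(\Delta\varphi_{ij}-\rho(\varphi_{ij})\bigr)
\]
is a combination of elements of $\mathfrak a$ with $v$-integral coefficients.
Each operator is a derivation of $\mathbf Z[[X,Y]]$ that annihilates $G$. Hence
$\mathcal D\mathfrak a\subset(G)+\mathfrak m^{T-k}$. All the series converge
$v$-adically at $(x,y)=(\beta,\gamma)$, where $G$ vanishes. Therefore
\begin{equation}\label{eq:small}
 |\Delta\,\mathcal D\Phi(\beta,\gamma)|_v\leq\delta_v^{T-k}\qquad(v\in S).
\end{equation}

On the other hand, the large powers cancel at $(\beta,\gamma)$. We have
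\[
 \mathcal D\Phi(\beta,\gamma)=Q(\beta,\gamma),\qquad
 Q=\sum_{i+j<C}x^{mi}y^{lj}\,\mathcal D\varphi_{ij}\in\mathbf Z[x,y].
\]
The partial degrees of $Q$ are at most $(E+1)k$. Each operator multiplies the
norm by at most $O(M)\max(1,\|G\|)$, so $\log\|Q\|\leq k\log M+o(MH)$. Since
$\log M\leq DH$,
\[
 h\bigl(Q(\beta,\gamma)\bigr)\leq(2E+D+2)kH+o(MH).
\]
If $Q(\beta,\gamma)\neq0$, then \eqref{eq:small} and the product formula give
\[
 h\bigl(Q(\beta,\gamma)\bigr)\geq(T-k)\kappa H-\log|\Delta|
 \geq(2E+D+3)kH-o(MH).
\]
These bounds are incompatible, because $k/M\to\eta>0$.
\end{proof}

The polynomials $A_{ij}$ are very small compared with the order of vanishing
just obtained. We first use this to place $(\beta,\gamma)$ on a curve.

\begin{lemma}\label{lem:curve}
There is an irreducible $G\in\mathbf Z[x,y]$ of bounded degree such that
$\log\|G\|=o(H)$ and $G(\beta,\gamma)=0$.
\end{lemma}

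\begin{proof}
Apply Lemma~\ref{lem:auxiliary} in setting (a), with $\eta=\kappa/2$. Let
$J\leq C^2$ be the number of nonzero $\varphi_{ij}$. Since $k<\min(m,l)$, no
two of them share a monomial, so they are linearly independent. They therefore
have a nonzero generalized Wronskian, formed with partial derivatives of order
less than $J$ \cite[Section~6.3]{BombieriGubler}. Multiply the row of the
derivative of order $(p,q)$ by $x^py^q$, and the column of $\varphi_{ij}$ by
$x^{mi}y^{lj}$. This gives a nonzero $W\in\mathbf Z[x,y]$ with
\begin{equation}\label{eq:W}
 \deg W=O(k),\qquad\log\|W\|=o(kH).
\end{equation}
A column operation replaces one of the functions by $\Phi$, which vanishes at
$(\beta,\gamma)$ to order greater than $k$. So the multiplicity of $W$ there is
at least $k-J\geq2\mu$, where $\mu=\lfloor k/3\rfloor$.

Let $W_1=\prod G_i^{e_i}$ be the product of those irreducible factors of $W$
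that vanish at $(\beta,\gamma)$, taken with their multiplicities. If some
$e_i\geq\mu$, then $G=G_i$ has the required properties by \eqref{eq:W} and (T2).

Suppose instead that every $e_i<\mu$. Each $G_i$ fails to divide some divided
partial derivative of $W$ of order $e_i$. There are at most $\deg W$ factors
$G_i$. Hence some combination $W_2$ of the divided derivatives of order less
than $\mu$, with integer coefficients between $0$ and $\deg W$, is divisible by
none of them. Both $W_1$ and $W_2$ satisfy \eqref{eq:W}. Their multiplicities
at $(\beta,\gamma)$ are at least $2\mu$ and $\mu$. Lemma~\ref{lem:resultant}
gives $2\mu^2h(\beta)=o(k^2H)$, contrary to \eqref{eq:hbeta}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:height}]
Take $G$ from Lemma~\ref{lem:curve}, and let $E$ bound its degree. For $v\in S$
we have $|G(1,1)|_v\leq\delta_v$. If the integer $G(1,1)$ were nonzero, this
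would give $\log\|G\|\geq\kappa H$. Hence $G(1,1)=0$.

Let $\Gamma$ be a component over $\overline{\mathbf Q}$ of the curve $G=0$ that
passes through $(\beta,\gamma)$. The components are conjugate, so $\Gamma$ also
contains $(1,1)$. Since $\beta,\gamma$ are multiplicatively independent, no
monomial $x^py^q$ with $(p,q)\neq(0,0)$ is constant on $\Gamma$. The divisors of
$x$ and $y$ on the smooth model of $\Gamma$ are therefore linearly independent.
Their coefficients are at most $E$ in absolute value. Cramer's rule at two
suitable places gives
\begin{equation}\label{eq:degree}
 \max(|p|,|q|)\leq2E\deg(x^py^q),
\end{equation}
where the degree is that of a function on $\Gamma$.

Apply Lemma~\ref{lem:auxiliary} in setting (b), and let $J\leq C^2$ be the
number of nonzero $\varphi_{ij}$. We claim that these functions are linearly
independent on $\Gamma$ if $\eta$ is small. None of them vanishes identically
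on $\Gamma$. Together they have at most $4E+JEk$ zeros and poles, and the genus
is at most $E^2$. Applying (T3) to a minimal linear relation, we would find two
distinct pairs $(i,j)$ and $(i',j')$ with
\[
 \deg\bigl(x^{m(i-i')}y^{l(j-j')}\bigr)\leq C_1k.
\]
Here $C_1$ depends only on $C$ and $E$, and so not on $\eta$. By
\eqref{eq:degree}, $\kappa M\leq2EC_1\eta M$. Fixing
$\eta<\kappa/(2EC_1)$ proves the claim.

Since $x$ is not constant on $\Gamma$, the polynomials $G$ and
$\partial G/\partial y$ are coprime. By Lemma~\ref{lem:resultant} and
\eqref{eq:hbeta}, the second does not vanish at $(\beta,\gamma)$. So this point
is smooth on $G=0$, and $\partial$ is a vector field on $\Gamma$ that is nonzero
there. It follows that $\Phi|_\Gamma$ vanishes there to order greater than $k$.

Form the Wronskian of the $J$ functions with respect to $\partial$, and
multiply the column of $\varphi_{ij}$ by $x^{mi}y^{lj}$. The result is a
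polynomial $W\in\mathbf Z[x,y]$ satisfying \eqref{eq:W}. By the claim, it does
not vanish identically on $\Gamma$, so it is coprime to $G$. A column operation
as above shows that its order on $\Gamma$ at $(\beta,\gamma)$ is at least $k-J$.
Lemma~\ref{lem:resultant} now gives
\[
 (k-J)h(\beta)\leq E\log\|W\|+\deg W\,\log\|G\|=o(kH).
\]
This contradicts \eqref{eq:hbeta}.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

Let $a<b<c<d$ be a $D(n)$-quadruple. In this section $s,t,x,y,z$ are the
nonnegative square roots of $ac+n$, $bc+n$, $ad+n$, $bd+n$ and $cd+n$.

Baker \cite{Baker} proved the following. If $p$ is an integer cubic with
distinct roots and with coefficients at most $\mathcal H$ in absolute value,
then every integer solution of $Y^2=p(X)$ has
$|X|<\exp((10^6\mathcal H)^{10^6})$. Applied to $(aX+n)(bX+n)(cX+n)$, this gives
\begin{equation}\label{eq:baker}
 \log d<\bigl(3\cdot10^6\max(c,|n|)^3\bigr)^{10^6}.
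\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
If the theorem is false, there is a sequence of quadruples with
\[
 \frac{\log c}{\log(2|n|)}\to\infty,\qquad\frac{\log d}{\log c}\to\infty.
\]
Put $F=\mathbf Q(\sqrt a,\sqrt b,\sqrt c)$ and
\[
 \beta=\frac{(s+\sqrt{ac})^2}{n},\qquad\gamma=\frac{(t+\sqrt{bc})^2}{n},\qquad
 H=3\log c,\qquad M=\frac{2\log d}{\log c}.
\]
For late terms of the sequence, $c^{1/2}\leq|\beta|,|\gamma|\leq c^3$ and
$h(\beta),h(\gamma)\leq H$. By \eqref{eq:baker}, $M\leq\exp(DH)$ for an
absolute integer $D\geq8$. We have
\[
 n(\beta-1)=2\sqrt{ac}\,(s+\sqrt{ac}),\qquad
 n(\gamma-1)=2\sqrt{bc}\,(t+\sqrt{bc}).
\]
Both numbers are divisible by $\sqrt c$, so
\[
 \ell(\beta,\gamma)\geq\tfrac12\log c-\log|n|\geq H/20.
\]

If $ac$ or $bc$ were a square, then $c\leq n^2$. If $ab$ were a square, then
$b\leq n^2$, and the identity $(at)^2-abs^2=na(a-b)$ would give $t\leq|n|^5$.
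Both conclusions fail for late terms. Thus $\beta$ and $\gamma$ are elements of
norm $1$ in distinct real quadratic fields. A common power is rational of norm
$1$, hence $\pm1$. Since $|\beta|,|\gamma|>1$, they are multiplicatively
independent.

Write
\[
 \xi=z\sqrt a+x\sqrt c=\xi_0\beta^m,\qquad
 \zeta=z\sqrt b+y\sqrt c=\zeta_0\gamma^l,
\]
with $1\leq|\xi_0|<|\beta|$ and $1\leq|\zeta_0|<|\gamma|$. Both $\log\xi$ and
$\log\zeta$ are $(\frac12+o(1))\log d$, so $m,l\in[M/20,M]$. Since
$n/\beta=(s-\sqrt{ac})^2$, the number $n^m\xi_0$ is an algebraic integer. Since
$az^2-cx^2=n(a-c)$, the conjugates of $\xi_0$ are among $\pm\xi_0$ and
$\pm n(a-c)/\xi_0$. Hence
\[
 h(\xi_0)\leq m\log|n|+3\log c=o(MH),
\]
and likewise $h(\zeta_0)=o(MH)$.

Finally, $2z\sqrt a=\xi+n(a-c)/\xi$ and $2z\sqrt b=\zeta+n(b-c)/\zeta$.
Eliminating $z$ shows that $(\beta^m,\gamma^l)$ is a zero of
\[
 P=\sqrt b\,\zeta_0V\bigl(\xi_0^2U^2+n(a-c)\bigr)
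  -\sqrt a\,\xi_0U\bigl(\zeta_0^2V^2+n(b-c)\bigr).
\]
This is a nonzero cubic over $F$ of height $o(MH)$, contrary to
Theorem~\ref{thm:height} with $\kappa=1/20$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that for every $i$ there is an irregular $D(n_i)$-quadruple whose third
element is at least $(2|n_i|)^i$. Dividing by $\sqrt{n_i}$ gives an irregular
admissible quadruple, contrary to Proposition~\ref{prop:regular}. Hence
$c<(2|n|)^K$ for an absolute constant $K$. After increasing $K$, the bound for
$d$ follows from \eqref{eq:baker}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
If $n$ is not a square, every $D(n)$-quadruple is irregular, and
Theorem~\ref{thm:main} gives both assertions. Let $n$ be a square, and let
$a_1<\cdots<a_5$ be a $D(n)$-quintuple. In the equation
\[
 n(a_4+a_5-a_1-p)^2=4(a_1p+n)(a_4a_5+n),
\]
the left side decreases and the right side increases for $0<p<a_4$. So the
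equation cannot hold for both $p=a_2$ and $p=a_3$. Thus $a_4$ and $a_5$ are the
two largest elements of an irregular quadruple, and Theorem~\ref{thm:main}
bounds them in terms of $n$.
\end{proof}

\end{document}
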